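\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ws}{W^s_{\rm loc}}
\newcommand{\Wu}{W^u_{\rm loc}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Lyapunov gaps and periodic optimization]{Lyapunov Gaps, Extremal Norms and Periodic Optimization without Bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37H15, 37D30, 37A05}
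\keywords{linear cocycles, dominated splitting, extremal norm, ergodic optimization, joint spectral radius}

\begin{document}

\begin{abstract}
Let $A$ be a H\"older cocycle over a transitive two-sided subshift of finite type. Without bunching, a uniform gap between periodic Lyapunov exponents need not give a dominated splitting. We prove that it always gives a H\"older extremal norm for the corresponding exterior power, and a dominated splitting over the Mather set. Our main application is a non-commutative version of Contreras' theorem: for an open and dense set of H\"older $\GL(2,\R)$-cocycles, the top Lyapunov exponent is maximized by a unique invariant measure, and this measure is periodic. In every dimension, we show that the Mather set of a generic cocycle has zero topological entropy, and we characterize domination by periodic data.
\end{abstract}
\maketitle

\section{Introduction}

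Let $f:\Sigma\to\Sigma$ be a transitive subshift of finite type and let $A:\Sigma\to\GL(d,\R)$ be a H\"older cocycle. We say that $A$ has a \emph{uniform periodic gap of index $k$} if, for some $c>0$,
\begin{equation}\label{eq:gap}
 \lambda_k(A,p)-\lambda_{k+1}(A,p)\ge c\quad\text{for every periodic point }p.
\end{equation}
A dominated splitting of index $k$ produces such a gap. The converse was proved by Kassel and Potrie \cite{KP} for locally constant cocycles, by Velozo \cite{Ve} for fiber-bunched cocycles in dimension two, by Park \cite{Pa} for typical fiber-bunched cocycles, and by Backes \cite{Ba} for strongly bunched cocycles. DeWitt and Gogolev \cite{DG} proved it when the periodic exponents are constant or nearly constant. For general H\"older cocycles it is false \cite{Ve}.

This paper asks which uniform structure a gap provides when there is no bunching at all. The answer concerns the fastest growing orbits. Let $\beta(A)$ be the largest value of the top Lyapunov exponent among invariant measures. We show that a gap of index one yields an \emph{extremal norm}, that is, a norm on the fibers in which no vector grows by more than $e^{\beta(A)}$ in one step. It also yields a dominated splitting over the supports of the measures attaining $\beta(A)$. Other indices are handled by exterior powers. One consequence is a necessary and sufficient condition for domination in terms of periodic data.

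We then use this structure to identify the maximizing measures. Our main result is that \emph{for an open and dense set of H\"older $\GL(2,\R)$-cocycles the maximizing measure is unique and is supported on a periodic orbit}. It holds for every H\"older exponent, and the statement involves no gap, bunching, positivity or irreducibility.

This problem has a long history. If $A$ depends on one coordinate of a full shift, then $e^{\beta(A)}$ is the joint spectral radius of a finite set of matrices. Lagarias and Wang \cite{LW} conjectured that it is always attained on a periodic orbit, and Bousch and Mairesse \cite{BM} disproved this with $2\times2$ matrices. The expectation that maximizing measures are nevertheless \emph{typically} of low complexity is discussed in Bochi's survey \cite{Bo}. For $d=1$, generic maximizing measures have zero entropy by Morris \cite{Mo1}, and are periodic by Contreras \cite{Co}; see also \cite{HLMXZ}. For $d\ge2$, Bochi and Rams \cite{BR} proved zero entropy for dominated one-step $2\times2$ cocycles satisfying a non-overlapping condition. Bochi and Garibaldi \cite{BGa} constructed extremal norms for irreducible strongly bunched cocycles and, extending \cite{Mo2}, studied dominated splittings over Mather sets. We know of no earlier extension of Contreras' theorem to a full space of H\"older matrix cocycles.

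For $d\ge3$ our results on periodicity are partial. We obtain generic zero entropy in the whole space, and generic periodicity in the open set where the gap is large.

\subsection{Why does domination not reduce the problem to dimension one?}
Over a dominated set, the top exponent is the average of the function $\psi=\log\norm{A|_E}$, where $E$ is the dominant line. If the gap is large, $\psi$ is as regular as $A$ up to a coboundary, and Contreras' theorem applies. If the gap is small, $\psi$ is in general rougher than $A$. Closing an orbit then costs more than an admissible scalar perturbation can repay, and the scalar argument breaks down.

In dimension two we turn this roughness to our advantage. After a perturbation, its leading term has a definite sign, which acts as a twist condition. The twist forces every non-periodic ergodic maximizing measure to come from an interval exchange. A further perturbation makes the lengths of the intervals rational, and this is incompatible with ergodicity.

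Several ingredients have known ancestors. The construction of the norm from pseudo-orbits follows the scalar construction in \cite{ST}, and the entropy estimate is the argument of \cite{Mo1}. Cross-ratio inequalities on Mather sets appear in \cite{BR}. Order-preserving maximizing sets and transversality are used in \cite{GSZ} for analytic functions over expanding circle maps.

\section{Statements}

We introduce the objects involved and then state the results.

\subsection{Subshifts of finite type}
Let $\Sigma$ be a transitive two-sided one-step subshift of finite type, with shift map $f$. Fix $\theta\in(0,1)$ and put
\[
 d_\theta(x,y)=\theta^{\min\{|i|\,:\,x_i\ne y_i\}},\qquad c_*=\tfrac12\log\theta^{-1}.
\]
Since $d_\theta^\alpha=d_{\theta^\alpha}$, working with Lipschitz maps covers every H\"older exponent. The sets $\Ws(x)$ and $\Wu(x)$ consist of the points that agree with $x$ at all $i\ge0$ and at all $i\le0$, respectively. If $x_0=y_0$, then $[x,y]$ is the point of $\Wu(x)\cap\Ws(y)$.

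A \emph{subshift} is a nonempty compact invariant set $K\subset\Sigma$. We write $K_\ell$ for the set of points of $\Sigma$ all of whose words of length $\ell$ occur in $K$. These subshifts of finite type decrease to $K$, and their entropies decrease to that of $K$. They are transitive if $K$ is minimal.

\subsection{Cocycles and maximizing measures}
Let $\cC_d$ be the space of Lipschitz maps $A:\Sigma\to\GL(d,\R)$, with the Lipschitz norm. The cocycle generated by $A$ is denoted by $A^n(x)$, $n\in\Z$. For an invariant probability measure $\mu$, the Lyapunov exponents are defined by
\[
 \lambda_1(A,\mu)+\dots+\lambda_k(A,\mu)=\inf_{n\ge1}\frac1n\int\log\norm{\Lambda^kA^n}\,d\mu .
\]
For a periodic point $p$ we use the measure $\mu_p$ on its orbit. Put
\[
 \beta(A)=\max_\mu\lambda_1(A,\mu),\qquad \gamma(A)=2\beta(A)-\beta(\Lambda^2A)\ge0,
\]
with $\gamma=\infty$ if $d=1$. Measures attaining $\beta(A)$ are called \emph{maximizing}. The \emph{Mather set} $\cM(A)$ is the closure of the union of their supports. Every maximizing measure satisfies $\lambda_1-\lambda_2\ge\gamma(A)$, and $\gamma(A)=0$ exactly when some maximizing measure has $\lambda_1=\lambda_2$.

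We call $A$ \emph{locked} if there is a periodic point $p$ such that $\mu_p$ is the only maximizing measure of every cocycle close to $A$. Locked cocycles form an open set.

\subsection{Extremal norms and dominated splittings}
A \emph{Lipschitz extremal norm} for $A$ is a family of norms $|\cdot|_x$ on $\R^d$ such that, for some $L$ and all $x,y,v$,
\[
 |A(x)v|_{fx}\le e^{\beta(A)}|v|_x,\qquad |v|_x\le e^{Ld_\theta(x,y)}|v|_y .
\]
A \emph{dominated splitting of index $k$} over a subshift $K$ is a continuous invariant splitting $\R^d=E(x)\oplus F(x)$, $x\in K$, with $\dim E=k$, for which $\norm{A^n(x)|_F}\,\norm{(A^n(x)|_E)^{-1}}$ decays exponentially, uniformly in $x$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Locked cocycles form an open and dense subset of $\cC_2$.
\end{theorem}

\begin{theorem}\label{thm:higher}
Let $d\ge1$.
\begin{enumerate}[label=\textup{(\roman*)}]
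\item For each $h>0$, the cocycles whose Mather set has topological entropy less than $h$ contain an open and dense subset of $\cC_d$. In particular, the Mather set of a generic cocycle has zero entropy.
\item Locked cocycles are dense in the open set $\{A\in\cC_d:\gamma(A)>c_*\}$.
\end{enumerate}
\end{theorem}

Both theorems rest on the following one.

\begin{theorem}\label{thm:gap}
Let $A\in\cC_d$ satisfy $\gamma(A)>0$. Then $A$ has a Lipschitz extremal norm, every invariant measure on $\cM(A)$ is maximizing, and $A$ has a dominated splitting of index one over $\cM(A)$.
\end{theorem}

\begin{remark}\label{rem:gap}
If $A$ satisfies \eqref{eq:gap}, then Theorem~\ref{thm:gap} applies to $B=e^\phi\Lambda^kA$ for every Lipschitz function $\phi$. Indeed, $\lambda_1(B,p)+\lambda_2(B,p)\le2\beta(B)-c$ for all periodic $p$, so $\gamma(B)\ge c$ by \eqref{eq:beta} below. The hypothesis cannot be dropped, since a constant Jordan block has no extremal norm.
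\end{remark}

The next consequence extends the theorem of \cite{DG} on constant periodic data.

\begin{corollary}
A H\"older cocycle $A$ has a dominated splitting of index $k$ over $\Sigma$ if and only if it satisfies \eqref{eq:gap} and there is a H\"older function $\phi$ with
\[
 \lambda_1(A,p)+\dots+\lambda_k(A,p)=\int\phi\,d\mu_p\quad\text{for every periodic }p .
\]
In particular, H\"older cocycles with the same exponents at each periodic point are dominated at the same indices.
\end{corollary}

\begin{proof}
If $A$ is dominated, take $\phi=\log|\det A|_E|$. Conversely, increase $\theta$ so that $A$ and $\phi$ are Lipschitz, and put $B=e^{-\phi}\Lambda^kA$. By \eqref{eq:beta}, every periodic measure maximizes $B$, so $\cM(B)=\Sigma$. By Remark~\ref{rem:gap} and Theorem~\ref{thm:gap}, $B$ is dominated at index one. The singular value criterion recalled below shows that $A$ is dominated at index $k$.
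\end{proof}

\section{Preliminaries}

We collect the results that we use without proof.

\subsection{The maximal exponent}
By \cite[Theorem A.3]{Mo3} and \cite[Theorem 1.4]{Ka},
\begin{equation}\label{eq:beta}
 \beta(A)=\inf_n\frac1n\log\sup_x\norm{A^n(x)}=\sup_{p\text{ periodic}}\lambda_1(A,p).
\end{equation}
The infimum is a limit, and the first equality also holds over any subshift. By \eqref{eq:beta}, the functions $\beta$ and $\gamma$ are continuous on $\cC_d$. The function $\lambda_1(A,\mu)$ is upper semicontinuous in $(A,\mu)$ and affine in $\mu$. Hence ergodic maximizing measures exist, and if $A_n\to A$, every limit of maximizing measures of the $A_n$ maximizes $A$.

\subsection{Two results from scalar ergodic optimization}

\begin{theorem}[Bressaud--Quas \cite{BQ}]\label{thm:BQ}
Let $K$ be a subshift and $\tau>0$. For all large $n$, the $n^{-\tau}$-neighborhood of $K$ contains a periodic orbit of period at most $n$.
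\end{theorem}

\begin{theorem}[Contreras \cite{Co}]\label{thm:Contreras}
On a transitive one-sided subshift of finite type, with any of the metrics $d_\theta$, the functions whose integral is maximized by a periodic measure are dense in the space of Lipschitz functions.
\end{theorem}

\subsection{Dominated splittings near a subshift}\label{sec:dom}
By \cite{BGo}, $A$ is dominated at index $k$ over $K$ if and only if the ratio $\sigma_{k+1}/\sigma_k$ of singular values of $A^n(x)$ decays exponentially, uniformly in $x\in K$.

Suppose that $A$ is dominated at index one over $K$, and that $\lambda_1-\lambda_2>c>0$ for every invariant measure on $K$. Domination persists on nearby orbits and under perturbation \cite{CP}. Thus, for $\ell$ large and $B$ in a bounded neighborhood $\cU$ of $A$, there is a dominated splitting $E\oplus F$ of $B$ over $Y=K_\ell$ with
\begin{equation}\label{eq:dom}
 \norm{B^n(x)|_F}\le Ce^{-cn}\norm{B^n(x)|_E}.
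\end{equation}
The bundles depend smoothly on $B$ in the uniform norm \cite{Ru}. The usual graph transform estimate shows that they are H\"older: if $d_\theta(x,y)=\theta^N$, then
\begin{equation}\label{eq:holder}
 \dist(E(x),E(y))+\dist(F(x),F(y))\le C\sum_{j=0}^Ne^{-cj}\theta^{N-j}.
\end{equation}
Here $\dist$ is the distance in the Grassmannian. The function $\psi_B=\log\norm{B|_E}$ is H\"older on $Y$, and $\lambda_1(B,\nu)=\int\psi_B\,d\nu$ for every invariant measure $\nu$ on $Y$.

\section{From a gap to an extremal norm}

In this section we prove Theorem~\ref{thm:gap}. The main step is a bound on the products of the cocycle. It is locally uniform in the cocycle, which will matter in Section~\ref{sec:loc}.

\begin{proposition}\label{prop:bounded}
If $\gamma(A)>0$, there is $M\ge1$ such that $\norm{B^n(x)}\le Me^{n\beta(B)}$ for all $B$ close to $A$, all $x$ and all $n\ge0$.
\end{proposition}

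\begin{proof}
Since $\beta$ is continuous, we may rescale and assume $\beta(A)=\beta(B)=0$. Choose $\eps_0>0$ with $100\eps_0<\min\{\gamma(A),\log\theta^{-1}\}$. By \eqref{eq:beta} there is $\ell$ such that $D=B^\ell$ and $\eps=\ell\eps_0$ satisfy
\[
 \norm D\le e^\eps,\qquad\norm{\Lambda^2D}\le e^{-100\eps},\qquad\theta^\ell\le e^{-100\eps}
\]
for all $B$ close to $A$. We regard $D$ as a cocycle over $g=f^\ell$. All constants below are independent of $B$.

Fix $x$, a unit vector $v$ and $n\ge1$. For $0\le i\le n$ write $D^i(x)v=e^{s_i}v_i$ with $\norm{v_i}=1$. Then $s_{i+1}\le s_i+\eps$, and we must bound $s_n$. Call an interval $[m,m']\subset[0,n]$ \emph{bad} if $s_{m'}-s_m<-4\eps(m'-m)$. Call a time \emph{good} if it lies in no bad interval.

\smallskip
\emph{Step 1. Let $i<j$, where $i$ is good or $0$, and $j$ is good or $n$. If there is no good time strictly between them, then $s_j-s_i\le\eps$.}

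The $j-i-1$ intermediate times are covered by bad intervals contained in $[i,j]$. A minimal subcover splits into two disjoint families, one of which covers at least half of these times. Its total length is at least $(j-i-1)/4$. Hence $s_j-s_i\le\eps(j-i)-\eps(j-i-1)=\eps$.

\smallskip
\emph{Step 2. There is $\eta>0$ such that, if $i<j$ are good, $d_\theta(g^ix,g^jx)\le\eta$ and $\norm{v_i-v_j}\le\eta$, then $s_j-s_i\le\log2$.}

For $i\le m\le m'\le j$ put $r(m)=\min\{m-i,j-m\}$ and $D_{m,m'}=D^{m'-m}(g^mx)$. Neither $[i,m']$ nor $[m,j]$ is bad, so
\[
 s_{m'}-s_m\ge-4\eps(m'-m)-5\eps r(m).
\]
Let $w$ be a unit vector and put $u_{m'}=D_{m,m'}v_m$, which has norm $e^{s_{m'}-s_m}$. Write $D_{m,m'}w=t_{m'}u_{m'}+w_{m'}$ with $w_{m'}\perp u_{m'}$. The bound on $\Lambda^2D$ gives
\[
 \frac{\norm{w_{m'}}}{\norm{u_{m'}}}\le\frac{e^{-100\eps(m'-m)}}{\norm{u_{m'}}^2}\le e^{-92\eps(m'-m)+10\eps r(m)}.
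\]
Moreover $|t_m|\le1$ and $|t_{m'+1}-t_{m'}|\le C\norm{w_{m'}}/\norm{u_{m'}}$. Summing, we obtain
\begin{equation}\label{eq:subproduct}
 \norm{D_{m,m'}}\le Ce^{10\eps r(m)}e^{s_{m'}-s_m}.
\end{equation}

Let $p$ be the point of period $(j-i)\ell$ that repeats the word of $x$ between the positions $i\ell$ and $j\ell$. Then $d_\theta(g^{m-i}p,g^mx)\le\eta e^{-100\eps r(m)}$. Put $G=e^{s_j-s_i}$ and $P=D^{j-i}(p)$. Expand $P$ in the differences $D(g^{m-i}p)-D(g^mx)$, and bound the products between consecutive differences by \eqref{eq:subproduct}. For $\eta\le1$ this gives
\[
 \norm{P-D_{i,j}}\le CG\Bigl(\prod_{m=i}^{j-1}\bigl(1+C\eta e^{-90\eps r(m)}\bigr)-1\Bigr)\le C\eta G .
\]
We also have $\norm{D_{i,j}}\le CG$ and $D_{i,j}v_i=Gv_j$. Therefore $Q=P/G$ satisfies $\norm Q\le C$ and $\norm{Qv_j-v_j}\le C\eta$. By compactness and continuity of the spectrum, $Q$ has an eigenvalue of modulus at least $1/2$ if $\eta$ is small enough. The spectral radius of $P$ is at most $1$, because $\beta(B)=0$. Hence $G\le2$.

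\smallskip
\emph{Step 3.} Partition the product of $\Sigma$ and the unit sphere into $N$ sets of diameter at most $\eta$. Starting from time $0$, go to the first good time $i$. Jump to the last good time $j$ for which $(g^jx,v_j)$ is in the same set as $(g^ix,v_i)$, go to the next good time, and repeat until time $n$ is reached. There are at most $N$ jumps. Steps 1 and 2 give $s_n\le N\log2+(N+1)\eps$.
\end{proof}

\begin{proposition}\label{prop:norm}
Suppose that $\beta(B)=0$, that $\norm{B^n}\le M$ for all $n\ge0$, and that $B$ is $H$-Lipschitz. Then $B$ has a Lipschitz extremal norm with $\norm v\le|v|_x\le M\norm v$ and with $L$ depending only on $M$, $H$ and $\theta$.
\end{proposition}

\begin{proof}
For points $y^0,\dots,y^{n-1}\in\Sigma$ put $\delta_j=d_\theta(fy^{j-1},y^j)$. We claim that, for $L=\max\{\log M,2MH/(1-\theta)\}$,
\begin{equation}\label{eq:pseudo}
 \norm{B(y^{n-1})\cdots B(y^0)}\le M\exp\Bigl(L\sum_j\delta_j\Bigr).
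\end{equation}
Cutting the product wherever $\delta_j=1$, we may assume that all $\delta_j<1$. Let $z\in\Sigma$ have the past of $y^0$, the symbols $z_i=(y^i)_0$ for $0\le i<n$, and then the future of $y^{n-1}$. If $(y^i)_{m-i}\ne z_m$, then $fy^{j-1}$ and $y^j$ differ at position $m-j$ for some $j$ between $i$ and $m$. Hence $d_\theta(f^iz,y^i)\le\max_j\theta^{|i-j|}\delta_j$. Expanding the product around $B^n(z)$ bounds its norm by $M\prod_i(1+MHd_\theta(f^iz,y^i))$, and \eqref{eq:pseudo} follows.

Now define
\[
 |v|_x=\sup\ \norm{B(y^{n-1})\cdots B(y^0)v}\exp\Bigl(-Ld_\theta(x,y^0)-L\sum_j\delta_j\Bigr),
\]
over all finite sequences, the empty one contributing $\norm v$. The bounds follow from \eqref{eq:pseudo}, and the Lipschitz property from the triangle inequality. Placing $x$ in front of a sequence shows that $|B(x)v|_{fx}\le|v|_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
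Assume $\beta(A)=0$. The two propositions give an extremal norm. Let $|\cdot|$ be any extremal norm. For a maximizing measure $\mu$ we have $\int\log|A^n|\,d\mu\ge0$, while $|A^n|\le1$. So $|A^n(x)|=1$ for all $x\in\cM(A)$ and $n\ge1$. Thus every invariant measure on $\cM(A)$ is maximizing. Since $\norm{\Lambda^2A^n}$ decays exponentially, the singular value criterion gives the dominated splitting.
\end{proof}

We record a by-product, still with $\beta(A)=0$. For $x\in\cM(A)$, choose unit vectors $w_n$ over $f^{-n}x$ with $|A^{2n}w_n|=1$. A limit $v$ of the vectors $A^nw_n$ is \emph{calibrated}, meaning that $|A^j(x)v|=1$ for all $j\in\Z$. The bundle $F$ is uniformly contracted, so a vector with bounded backward orbit lies in $E$. Hence
\begin{equation}\label{eq:isometry}
 A|_E\text{ is an isometry over }\cM(A),\text{ for every extremal norm.}
\end{equation}

\section{Localizing the Mather set}\label{sec:loc}

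Here we use scalar perturbations to confine the Mather set, to make its entropy small, and to make the masses of cylinders rational.

We say that $A$ is \emph{localized at} a minimal subshift $K$ if $\gamma(A)>0$ and, for every $\ell$, we have $\cM(B)\subset K_\ell$ for all $B$ close enough to $A$.

\begin{proposition}\label{prop:loc}
Let $\gamma(A)>0$ and let $K\subset\cM(A)$ be minimal. For every $\eps>0$, the cocycle $A_\eps=e^{-\eps d_\theta(\cdot,K)}A$ is localized at $K$. If $K$ is a periodic orbit, then $A_\eps$ is locked.
\end{proposition}

\begin{proof}
Assume $\beta(A)=0$. Then $\beta(A_\eps)=0$, $\gamma(A_\eps)\ge\gamma(A)$ and $K\subset\cM(A_\eps)$. Suppose that $B_n\to A_\eps$ and $\cM(B_n)\not\subset K_\ell$. We may assume $\beta(B_n)=0$. By invariance, $\cM(B_n)$ contains a point whose word at positions $0,\dots,\ell-1$ does not occur in $K$, and there is a calibrated vector over this point.

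By Propositions~\ref{prop:bounded} and~\ref{prop:norm}, the $B_n$ have uniformly bounded and equicontinuous extremal norms. Passing to a limit, we obtain an extremal norm $|\cdot|'$ for $A_\eps$, a point $x\notin K$, and a vector $v$ such that $v_j=A_\eps^j(x)v$ satisfies $|v_j|'=1$ for all $j\in\Z$.

Let $|\cdot|$ be an extremal norm for $A$. Then
\[
 |v_{j+1}|\le e^{-\eps d_\theta(f^jx,K)}|v_j|,
\]
and $|v_j|$ is bounded away from $0$ and $\infty$. Hence $d_\theta(f^jx,K)\to0$ as $j\to\pm\infty$, and $|v_j|$ tends to limits $r_\pm$ with $r_+<r_-$. If $(y,w)$ is a limit point of $(f^jx,v_j)$ as $j\to\pm\infty$, then $y\in K$ and $w$ has a bounded orbit. So $w\in E(y)$, and $|w|/|w|'=r_\pm$. But by \eqref{eq:isometry} the ratio of the two norms on $E$ is a continuous invariant function on $K$. It is therefore constant, a contradiction.

If $K$ is a periodic orbit, then $K_\ell=K$ for large $\ell$.
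\end{proof}

\begin{lemma}\label{lem:approx}
Let $\gamma(A)>0$ and $\tau>0$. For all large $n$ there is a periodic point $p$ of period at most $n$ with $\lambda_1(A,p)\ge\beta(A)-n^{-\tau}$.
\end{lemma}

\begin{proof}
Let $K=\cM(A)$ and let $Y=K_\ell$ be as in Section~\ref{sec:dom}. Computed in a Lipschitz extremal norm, $\psi_A-\beta(A)$ is H\"older on $Y$ and vanishes on $K$, by \eqref{eq:isometry}. Apply Theorem~\ref{thm:BQ} with a larger exponent.
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $\gamma(A)>0$ and $h>0$. There are arbitrarily small Lipschitz functions $\phi$ such that $e^\phi A$ is localized at a minimal subshift of entropy less than $h$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ small, $T>1/h$ and $\tau>T\log\theta^{-1}$. Let $O$ be the orbit given by Lemma~\ref{lem:approx}, and let $\nu$ maximize $B=e^{-\eps d_\theta(\cdot,O)}A$. Comparing $\nu$ with the measure on $O$ gives $\eps\int d_\theta(\cdot,O)\,d\nu\le n^{-\tau}$.

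Put $N=\lfloor T\log n\rfloor$. At most $n$ words of length $2N-1$ occur in $O$. The remaining ones have total $\nu$-mass at most $n^{-\tau}\theta^{-N}/\eps$, which tends to $0$. Hence the entropy of $\nu$ is at most $\log(2n)/(2N-1)+o(1)$, which is less than $h$ for large $n$. As $\eps$ is small, $\gamma(B)>0$. By Theorem~\ref{thm:gap} and the variational principle, $\cM(B)$ has entropy less than $h$. Now apply Proposition~\ref{prop:loc}.
\end{proof}

\begin{lemma}\label{lem:rational}
Let $\gamma(A)>0$ and $L\ge1$. There are arbitrarily small Lipschitz functions $\phi$ such that every maximizing measure of $e^\phi A$ gives rational mass to each cylinder of length $L$.
\end{lemma}

\begin{proof}
Let $V_1,\dots,V_m$ be the cylinders on the positions $0,\dots,L-1$. Put $\phi_t=\sum t_i\mathbf 1_{V_i}$ and $\beta(t)=\beta(e^{\phi_t}A)$, for $t$ in a ball about $0\in\R^m$ on which $\gamma>0$. Write $r(\mu)=(\mu(V_i))_i$. The function $\beta(t)$ is convex. Where it is differentiable, $r(\mu)=\nabla\beta(t)$ for every maximizing measure $\mu$.

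Let $\mathcal R_n$ be the set of vectors $r(\mu_p)$ with $p$ of period at most $n$. It has $O(n^{m+1})$ elements, at mutual distance at least $n^{-2}$. For such a vector $r$ define the affine function
\[
 \beta_r(t)=\sup\{\lambda_1(A,p):p\text{ periodic},\ r(\mu_p)=r\}+r\cdot t\le\beta(t).
\]
Take $\tau=2m+6$. The parameters $t$ for which $|\beta_r(t)-\beta_{r'}(t)|\le n^{-\tau}$ for two distinct $r,r'\in\mathcal R_{n+1}$ have Lebesgue measure $O(n^{2m+4-\tau})$. By the Borel--Cantelli lemma, almost every $t$ has this property for only finitely many $n$.

Fix such a $t$ at which $\beta$ is differentiable. By Lemma~\ref{lem:approx}, for large $n$ there is $r_n\in\mathcal R_n$ with $\beta_{r_n}(t)\ge\beta(t)-n^{-\tau}$. It follows that $r_n=r_{n+1}$ for all large $n$. The limiting value $r$ satisfies $\beta_r(t)=\beta(t)$. Thus $\nabla\beta(t)=r$, which is rational.
\end{proof}

\section{Rectangles and the case of a large gap}

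In this section we measure the regularity of $\psi_B$ modulo coboundaries. The resulting formula will be used for both large and small gaps.

Let $Y=K_\ell$ and $\cU$ be as in Section~\ref{sec:dom}, and let $B\in\cU$. For $x,y\in Y$ with $d_\theta(x,y)\le\theta^\ell$, both brackets lie in $Y$, and we define
\[
 J(x,y)=\sum_{n\in\Z}\bigl(\psi_B(f^nx)+\psi_B(f^ny)-\psi_B(f^n[x,y])-\psi_B(f^n[y,x])\bigr).
\]
The series converges absolutely. Its value does not change if the Euclidean norm is replaced by another continuous norm. Nor does it change if $x$ and $y$ are shifted, as long as position $0$ stays inside their common block. So $J$ makes sense for any two points sharing a long block: we move the center of the block to position $0$.

Let $\xi_x$ span $E(x)$ and let $\eta_x$ be a covector with kernel $F(x)$.

\begin{lemma}\label{lem:rectangle}
For $\delta=d_\theta(x,y)$ small, and uniformly in $B\in\cU$,
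\[
 J(x,y)=\log\left|\frac{\eta_x(\xi_x)\,\eta_y(\xi_y)}{\eta_y(\xi_x)\,\eta_x(\xi_y)}\right|+O(\delta).
\]
Moreover, $E$ is Lipschitz along local unstable sets and $F$ is Lipschitz along local stable sets.
\end{lemma}

\begin{proof}
Take $\xi_x,\xi_y,\eta_x,\eta_y$ of norm one. Let $z\in\Wu(x)\cap Y$ with $d_\theta(x,z)\le\delta$, and put $\xi^{(n)}=B^n(f^{-n}z)B^{-n}(x)\xi_x$. By \eqref{eq:dom} and the H\"older continuity of $\psi_B$, the product $\norm{B^n(f^{-n}z)}\,\norm{B^{-n-1}(x)\xi_x}$ is bounded. Hence $\norm{\xi^{(n+1)}-\xi^{(n)}}\le C\theta^n\delta$, and $\xi^{(n)}$ converges to a vector $\xi_z=\xi_x+O(\delta)$. The same estimate at time $-n$ gives
\[
 \norm{B^{-n}(z)\xi_z-B^{-n}(x)\xi_x}\le C\theta^n\delta\,\norm{B^{-n}(x)\xi_x}.
\]
So the backward iterates of $\xi_z$ approach $E$, which forces $\xi_z\in E(z)$. Their norms are asymptotic to those of the backward iterates of $\xi_x$. The adjoint cocycle gives the corresponding statement for covectors along local stable sets. This proves the last assertion.

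Choose in this way the vectors and covectors at $z=[x,y]$ and $z'=[y,x]$. Then $\xi_z,\xi_{z'},\eta_z,\eta_{z'}$ are $O(\delta)$-close to $\xi_x,\xi_y,\eta_y,\eta_x$, respectively. At each of the four corners $w$ we have
\[
 |\eta_w(\xi_w)|=\norm{\eta_wB^n(w)^{-1}}\,\norm{B^{-n}(w)\xi_w}\;\omega(f^nw)\exp\sum_{j=-n}^{n-1}\psi_B(f^jw),
\]
where $\omega$ is the sine of the angle between $E$ and $F$. In the alternating product over the corners, the first three factors cancel as $n\to\infty$. Thus
\[
 e^{J(x,y)}=\left|\frac{\eta_x(\xi_x)\,\eta_y(\xi_y)}{\eta_z(\xi_z)\,\eta_{z'}(\xi_{z'})}\right|.
\]
All four pairings are bounded away from zero, and the formula follows.
\end{proof}

\begin{proposition}\label{prop:large}
Suppose that $\gamma(A)>0$, and that either $d=1$ or every maximizing measure satisfies $\lambda_1-\lambda_2>c_*$. Then $A$ is a limit of locked cocycles.
\end{proposition}

\begin{proof}
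By Proposition~\ref{prop:loc} we may assume that $A$ is localized at some $K$. The function $\lambda_1-\lambda_2$ is lower semicontinuous on the invariant measures of $K$, so we may take $c>c_*$ in \eqref{eq:dom}. By \eqref{eq:holder}, $E$ and $F$ are then H\"older with exponent $1/2$. The numerator and the denominator in Lemma~\ref{lem:rectangle} differ by $(\eta_x\wedge\eta_y)(\xi_x\wedge\xi_y)=O(\delta)$. Hence $J=O(\delta)$. In other words, $J=O(\theta^{n/2})$ for points sharing a block of length $n$.

Write $\psi=\psi_A$. For $x\in Y$, choose $\bar x\in Y$ that agrees with $x$ at positions $0,\dots,\ell-1$ and depends only on this word. Let $x^*$ agree with $\bar x$ at negative positions and with $x$ elsewhere. Define
\[
 u(x)=\sum_{n\ge0}\bigl(\psi(f^nx)-\psi(f^nx^*)\bigr)+\sum_{n<0}\bigl(\psi(f^n\bar x)-\psi(f^nx^*)\bigr)
\]
and $\psi^+=\psi+u\circ f-u$. If $x$ and $y$ agree at positions $0,\dots,n$, with $n$ large, the terms involving $\bar x$ and $\overline{fx}$ cancel, and we get
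\[
 \psi^+(x)-\psi^+(y)=J\bigl(x^*,f^{-1}((fy)^*)\bigr)=O(\theta^{n/2}).
\]
So $\psi^+$ is a function on the one-sided shift, Lipschitz for the parameter $\theta^{1/2}$. Theorem~\ref{thm:Contreras} gives a function $\phi^+$ in the same space, of norm at most $\eps$, such that $\psi^++\phi^+$ is maximized on $Y$ by a periodic measure.

Let $\phi_n$ depend only on $x_0,\dots,x_{2n}$, with $|\phi^+-\phi_n|\le\eps\theta^n$. The function
\[
 \phi=\phi_0+\sum_{n\ge1}(\phi_n-\phi_{n-1})\circ f^{-n}
\]
has the same averages as $\phi^+$, and its Lipschitz norm for $d_\theta$ is $O(\eps)$. Extend it to $\Sigma$ with the same bound. For small $\eps$ we have $\cM(e^\phi A)\subset Y$, so $e^\phi A$ has a periodic maximizing measure. Proposition~\ref{prop:loc} completes the proof.
\end{proof}

\section{Small gaps: putting the invariant lines in general position}\label{sec:position}

This section and the next are devoted to the following statement.

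\begin{proposition}\label{prop:small}
Let $A\in\cC_2$. Suppose that $\gamma(A)>0$ and that every maximizing measure satisfies $\lambda_1-\lambda_2<c_*$. Then $A$ is a limit of locked cocycles.
\end{proposition}

\subsection{The setting}
For a maximizing measure $\nu$ we have $\lambda_1-\lambda_2=2\beta(A)-\int\log|\det A|\,d\nu$. So the hypotheses define an open set. Put $c=\gamma(A)/2$, and note that $c<c_*/2$. By Lemma~\ref{lem:entropy}, after a small perturbation we may assume that $\gamma(A)>c$ and that $A$ is localized at a minimal subshift $K$ of entropy less than $c/4$. If $K$ is a periodic orbit we are done, so assume that it is not.

Take $Y=K_\ell$ and $\cU$ as in Section~\ref{sec:dom}. For $B\in\cU$ and $x\in Y$, choose unit vectors $e(x)\in E(x)$ and $e'(x)\in F(x)$ forming a positively oriented basis. They are determined up to a common sign. In these bases $B^n(x)$ is diagonal. Let $\kappa_n(x)$ be its second entry divided by its first, and put $\kappa=\kappa_1$. Then $\kappa$ has the sign of $\det B$. For $\ell$ large and $\cU$ small, there is $c'<c_*$ such that
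\begin{equation}\label{eq:kappa}
 C^{-1}e^{-c'n}\le|\kappa_n(x)|\le Ce^{-cn},
\end{equation}
and the entropy of $Y$ is less than $c/4$. We will increase $\ell$ once more, and then shrink $\cU$ so that $\cM(B)\subset Y$ for all $B\in\cU$.

By \eqref{eq:kappa}, $B$ is fiber-bunched over $Y$. Hence the holonomies
\[
 H^s_{y,x}=\lim_{n\to\infty}B^n(x)^{-1}B^n(y),\qquad H^u_{y,x}=\lim_{n\to\infty}B^{-n}(x)^{-1}B^{-n}(y)
\]
exist for $y\in\Ws(x)$ and $y\in\Wu(x)$, respectively. They satisfy the usual composition and equivariance rules, and they equal $\Id+O(d_\theta(x,y))$; see \cite{Vi}. The stable holonomy preserves $F$ and the unstable one preserves $E$. Define real numbers $a(x,y)$ and $b(x,y)$ by
\[
 H^s_{y,x}E(y)=\R\bigl(e(x)+a(x,y)e'(x)\bigr),\qquad H^u_{y,x}F(y)=\R\bigl(e'(x)+b(x,y)e(x)\bigr).
\]
Equivariance gives
\begin{equation}\label{eq:equiv}
 a(fx,fy)=\kappa(x)\,a(x,y),\qquad b(f^{-1}x,f^{-1}y)=\kappa(f^{-1}x)\,b(x,y).
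\end{equation}
Consider the compact sets of pairs of points of $Y$
\[
 Z^s=\{(x,y):y\in\Ws(x),\ x_{-1}\ne y_{-1}\},\qquad Z^u=\{(x,y):y\in\Wu(x),\ x_1\ne y_1\}.
\]

\subsection{General position}

\begin{lemma}\label{lem:position}
If $\ell$ is large, there are cocycles $B$ arbitrarily close to $A$ for which $a$ does not vanish on $Z^s$ and $b$ does not vanish on $Z^u$.
\end{lemma}

\begin{proof}
We treat $a$. The statements for $b$ follow by passing to the inverse cocycle over $f^{-1}$.

\smallskip
\emph{Step 1. If two pairs in $Z^s$ agree at positions $-m,\dots,m$, their values of $a$ differ by $O(e^{-cm})$, uniformly in $B\in\cU$.}

By \eqref{eq:holder}, this estimate holds for $E$ and $F$. Put $n=\lfloor m/2\rfloor$. Since $e^{c'}\theta<e^{-c_*}$, the holonomy $H^s_{y,x}$ differs from $B^n(x)^{-1}B^n(y)$ by $O(e^{-c_*n})$. If $x'$ agrees with $x$ at positions $-m,\dots,m$, then
\[
 B^n(x)^{-1}B^n(x')=\Id+O\Bigl(\sum_{j<n}e^{c_*j}\theta^{m-j}\Bigr)=\Id+O(e^{-c_*m/2}),
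\]
and likewise for $y$. As $c<c_*/2$, the claim follows.

\smallskip
\emph{Step 2. For every $(x,y)\in Z^s$ with $x,y\in K$, there is a Lipschitz matrix function $G$ such that $a(x,y)$ has nonzero derivative at $t=0$ along $A(\Id+tG)$.}

Write $H_j=H^s_{f^jy,f^jx}$ and $H=H_0$. Differentiating the limit that defines $H$ gives
\begin{equation}\label{eq:derivative}
 \dot HH^{-1}=\sum_{j\ge0}A^j(x)^{-1}\bigl(H_jG(f^jy)H_j^{-1}-G(f^jx)\bigr)A^j(x).
\end{equation}
The terms are $O(e^{c'j}\theta^j)$, so the series converges uniformly. The same is true at every $B\in\cU$. Thus the derivative of $a$ depends continuously on the cocycle and on the pair.

Let $R$ be large, and let $V$ be the cylinder of points that agree with $f^Rx$ at positions $-R-1,\dots,0$. Put $G=\mathbf 1_VG_0$, where $G_0e(f^Rx)=e'(f^Rx)$ and $G_0e'(f^Rx)=0$. The uniform norm of $G$ is bounded independently of $R$. Hence the derivatives of $E$ and $F$ are $O(1)$, and deleting $H_j^{\pm1}$ from \eqref{eq:derivative} causes an error $O(1)$. It remains to examine
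\[
 \sum_{j\ge0}\bigl(\mathbf 1_V(f^jy)-\mathbf 1_V(f^jx)\bigr)A^j(x)^{-1}G_0A^j(x).
\]
The terms with $j>R$ vanish. Since $f^Ry\notin V$, the term $j=R$ sends $e(x)$ to $-e'(x)/\kappa_R(x)$ and kills $e'(x)$. It contributes $-1/\kappa_R(x)$ to the derivative of $a$.

If the term $j=R-i$ is nonzero, with $i>0$, then the word $x_0\dots x_R$ has period $i$. As $K$ has no periodic points, this forces $i\ge i(R)$, where $i(R)\to\infty$. By \eqref{eq:kappa}, such a term has norm at most $Ce^{-ci}/|\kappa_R(x)|$. Therefore the derivative of $a(x,y)$ equals
\[
 -\frac{1+o(1)}{\kappa_R(x)}+O(1),
\]
which is nonzero for large $R$.

\smallskip
\emph{Step 3.} By compactness, finitely many directions $G_1,\dots,G_r$ suffice in Step 2 for all pairs in $K$, for both $a$ and $b$. Put $B_t=A(\Id+\sum t_iG_i)$. By continuity, if $\ell$ is large and $t$ ranges over a small cube about $0$, then for each pair in $Z^s$ one of the partial derivatives of $a$ is bounded away from zero on the whole cube, uniformly in the pair. So, for each pair, the parameters with $|a|\le\eps$ have Lebesgue measure $O(\eps)$.

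Group the pairs in $Z^s$ according to their coordinates $-m,\dots,m$. Since $Y$ has entropy less than $c/4$, there are $o(e^{cm})$ groups. If $a$ vanishes at some pair, then by Step 1 it is $O(e^{-cm})$ at a fixed representative of its group. Hence the parameters for which $a$ has a zero in $Z^s$ have measure at most $o(e^{cm})\,O(e^{-cm})$, which tends to zero. Almost every $t$ in the cube is therefore suitable.
\end{proof}

\section{From the twist condition to periodicity}

We now show that general position forces an order on the Mather set, and we use this order to finish the proof of Proposition~\ref{prop:small}.

Fix $B\in\cU$ as in Lemma~\ref{lem:position}. Multiplying $B$ by a positive function does not change $E$, $F$, $\kappa$, $a$ or $b$. Choose $R$ such that the coordinates $-R,\dots,R$ determine the sign of $\det B$, the sign of $a$ on $Z^s$ and the sign of $b$ on $Z^u$.

\subsection{Two orders}
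Let $N\ge R+\ell$ be large and let $U$ be a cylinder of $Y$ on the positions $-N,\dots,N$. By the \emph{past} and the \emph{future} of a point of $U$ we mean its coordinates $i<-N$ and $i>N$. For $x,y\in U$ define
\[
 x<_-y\iff a(x,[y,x])>0,\qquad x<_+y\iff b(x,[x,y])<0 .
\]
Suppose that the last disagreement of the pasts is at position $-i$. By \eqref{eq:equiv}, $a(x,[y,x])$ is $\kappa_{i-1}(f^{1-i}x)$ times a value of $a$ on $Z^s$. Hence it is nonzero, and
\begin{equation}\label{eq:local}
 \text{whether }x<_-y\text{ depends only on the coordinates }-i-R,\dots,N .
\end{equation}
In particular the relation depends only on the pasts, so we may compare pasts by giving them a common future.

Let $w,x,y\in U$ have the same future. The map $H^s_{x,w}$ is close to the identity and sends $F(x)$ to $F(w)$, so it acts on slopes by an increasing affine map. Thus $a(x,y)$ has the sign of $a(w,y)-a(w,x)$. It follows that $<_-$ is a linear order on the pasts, induced by a continuous injection into $\R$. In the same way, $<_+$ is a linear order on the futures and satisfies the mirror image of \eqref{eq:local}.

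\begin{lemma}\label{lem:twist}
For $N$ large the following holds for every cocycle $B'=e^\phi B\in\cU$. If $x,y\in\cM(B')\cap U$ have different pasts and different futures, then $x<_-y$ if and only if $x<_+y$.
\end{lemma}

\begin{proof}
Computed in an extremal norm, $\psi_{B'}-\beta(B')$ is nonpositive on $Y$ and vanishes on $\cM(B')$, by \eqref{eq:isometry}. Hence $J(x,y)\ge0$.

Suppose that the common block of $x$ and $y$ consists of the positions strictly between $-i$ and $j$. Put $a=a(x,[y,x])$ and $b=b(x,[x,y])$. By \eqref{eq:kappa}, \eqref{eq:equiv} and Lemma~\ref{lem:position},
\[
 C^{-1}e^{-c'(i+j)}\le|ab|\le Ce^{-c(i+j)}.
\]
Both $J$ and the product $ab$ are unchanged when we move the center of the block to position $0$. After doing so, $\delta=d_\theta(x,y)=O(e^{-c_*(i+j)})$.

By the Lipschitz statement in Lemma~\ref{lem:rectangle}, and because the holonomies are $\Id+O(\delta)$, the line $E(y)$ is spanned by $e(x)+(a+O(\delta))e'(x)$. Similarly, $F(y)$ is spanned by $e'(x)+(b+O(\delta))e(x)$. Substituting in the formula of that lemma gives
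\[
 J(x,y)=\log(1-ab)+O(e^{-c_*(i+j)}).
\]
Since $c'<c_*$ and $i,j>N$, the error is smaller than the main term when $N$ is large. Therefore $J(x,y)\ge0$ forces $ab<0$, which is the assertion.
\end{proof}

\subsection{Rational masses force a periodic orbit}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Fix $N$ as in Lemma~\ref{lem:twist} and put $L=2N+R+2$. By Lemma~\ref{lem:rational}, there are $B'=e^\phi B\in\cU$ arbitrarily close to $B$, an ergodic maximizing measure $\mu$ of $B'$, and an integer $q\ge1$, such that all cylinders of length $L$ have mass in $q^{-1}\Z$. We claim that $\mu$ is periodic. By Proposition~\ref{prop:loc}, this will finish the proof.

Suppose that it is not. Then the points with a given past have measure zero. Otherwise, Poincar\'e recurrence would show that this past is periodic, and the ergodic theorem that $\mu$ is periodic. The same holds for futures. For $x$ in a cylinder $U$ as above, put
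\[
 \Phi(x)=\mu\{y\in U:y<_-x\}.
\]
The values of $\Phi$ on $U$ are uniformly distributed in $[0,\mu(U)]$. By Lemma~\ref{lem:twist}, for $\mu$-almost every $x$ we may replace $<_-$ by $<_+$ in this definition.

Let $U'$ be the cylinder containing $fx$, and put $V=U\cap f^{-1}U'$. A point $y\in U\setminus V$ differs from $x$ at position $N+1$. By the mirror image of \eqref{eq:local}, the set $\{y\in U\setminus V:y<_+x\}$ is a union of cylinders of length $L$. Using Lemma~\ref{lem:twist} again, we get
\[
 \Phi(x)\equiv\mu\{y\in V:y<_+x\}=\mu\{y\in V:y<_-x\}\pmod{q^{-1}}.
\]
Likewise, a point of $U'\setminus fV$ differs from $fx$ at position $-N-1$. So \eqref{eq:local} and the invariance of $\mu$ give
\[
 \Phi(fx)\equiv\mu\{y\in V:fy<_-fx\}\pmod{q^{-1}}.
\]
By \eqref{eq:equiv}, $f$ preserves or reverses the order $<_-$ on $V$, according to the sign of $\det B$. As $\mu(V)\in q^{-1}\Z$, we conclude that
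\[
 \Phi(fx)\equiv\pm\Phi(x)\pmod{q^{-1}}\quad\text{for $\mu$-almost every }x.
\]
Thus $\cos(2\pi q\Phi)$ is invariant. It is not constant almost everywhere, because $\Phi$ is uniformly distributed on each $U$. This contradicts the ergodicity of $\mu$.
\end{proof}

\section{The final step}

It remains to deal with a gap equal to $c_*$ and with the absence of a gap.

\begin{lemma}\label{lem:border}
Every $A\in\cC_2$ with $\gamma(A)>0$ is a limit of cocycles that satisfy the hypotheses of Proposition~\ref{prop:large} or of Proposition~\ref{prop:small}.
\end{lemma}

\begin{proof}
Write
\[
 \Delta(B,\nu)=\lambda_1(B,\nu)-\lambda_2(B,\nu)=2\lambda_1(B,\nu)-\int\log|\det B|\,d\nu .
\]
For small $s$ put $B^{[s]}=|\det B|^{-s/(1+2s)}B$. This cocycle has the same function $\Delta$ as $B$, and its maximizing measures are those that maximize $\lambda_1(B,\cdot)+s\Delta(B,\cdot)$.

Suppose that some maximizing measure $\mu$ of $A$ has $\Delta(A,\mu)<c_*$. For small $s<0$, every maximizing measure $\nu$ of $A^{[s]}$ then satisfies $\Delta(A,\nu)\le\Delta(A,\mu)<c_*$, and we are done.

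Otherwise, by Proposition~\ref{prop:loc}, we may assume that $A$ is localized at some $K$, and that $\Delta(A,\mu)\ge c_*$ for a maximizing measure $\mu$. Take $Y$ and $\cU$ as in Section~\ref{sec:dom}, with $\cM(B)\subset Y$ for $B\in\cU$. Fix a small $s>0$ with $A^{[s]}\in\cU$. Let $\Pi$ be the projection onto $F$ along $E$, and let $Q$ be a locally constant matrix function with $\norm{Q-\Pi}\le\eps$ on $Y$. Put $A_t=A(\Id-tQ)$ for small $t>0$.

Over $Y$, the cocycle $A(\Id-t\Pi)$ has the same top exponents as $A$, and it is uniformly $O(\eps t)$-close to $A_t$. Also $\log\det(\Id-tQ)=-t+O(\eps t+t^2)$. So, if $\eps$ and then $t$ are small, every invariant measure $\nu$ on $Y$ satisfies
\[
 |\lambda_1(A_t,\nu)-\lambda_1(A,\nu)|\le C\eps t,\qquad\Delta(A_t,\nu)\ge\Delta(A,\nu)+t/2 .
\]
For small $t$ we have $A_t^{[s]}\in\cU$. Let $\nu$ maximize this cocycle. Comparing $\nu$ with $\mu$, and using $\lambda_1(A,\nu)\le\lambda_1(A,\mu)$, we get
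\[
 s\Delta(A_t,\nu)\ge s(c_*+t/2)-2C\eps t .
\]
If $4C\eps<s$, this gives $\Delta(A_t,\nu)>c_*$.
\end{proof}

\begin{lemma}\label{lem:open}
Let $Y$ be a subshift and let $\mathcal V\subset\cC_d$ be open. If every $B\in\mathcal V$ has a maximizing measure supported on $Y$, then $\cM(B)\subset Y$ for every $B\in\mathcal V$.
\end{lemma}

\begin{proof}
Otherwise, multiplying $B$ by $e^{td_\theta(\cdot,Y)}$, with $t>0$ small, would increase $\beta$ without changing the exponents of the measures on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:border} and Propositions~\ref{prop:large} and~\ref{prop:small}, locked cocycles are dense in $\{\gamma>0\}$. It remains to consider an open set $\mathcal V$ on which $\gamma=0$, that is, $2\beta(B)=\beta(\det B)$.

By Proposition~\ref{prop:large} in dimension one, a small scalar perturbation of a given cocycle in $\mathcal V$ has locked determinant, say at the periodic point $p$. For all $B$ close to this perturbation,
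\[
 \lambda_1(B,p)\ge\tfrac12\int\log|\det B|\,d\mu_p=\tfrac12\beta(\det B)=\beta(B).
\]
By Lemma~\ref{lem:open}, $\mu_p$ is the only maximizing measure of each such $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Part (ii) follows from Proposition~\ref{prop:large}. For (i), let $m(A)$ be the largest $m\le d$ with $\beta(\Lambda^mA)=m\beta(A)$. This integer is upper semicontinuous in $A$, so it is locally constant on an open and dense set. Let $\mathcal V$ be an open set on which it equals $m$.

For $A\in\mathcal V$, the maximizing measures of $\Lambda^mA$ satisfy $\lambda_1(A,\cdot)=\dots=\lambda_m(A,\cdot)=\beta(A)$. If $m<d$, they also satisfy $\lambda_{m+1}(A,\cdot)<\beta(A)$, by the maximality of $m$. Hence $\gamma(\Lambda^mA)>0$. Apply Lemma~\ref{lem:entropy} to $\Lambda^mA$, noting that $e^\phi\Lambda^mA=\Lambda^m(e^{\phi/m}A)$. We obtain a nonempty open set $\mathcal V'\subset\mathcal V$, arbitrarily close to $A$, and a subshift $Y$ of entropy less than $h$, such that $\cM(\Lambda^mB)\subset Y$ for all $B\in\mathcal V'$. Each $B\in\mathcal V'$ then has a maximizing measure on $Y$, and Lemma~\ref{lem:open} gives $\cM(B)\subset Y$.
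\end{proof}

\begin{remark}
The essential use of $d=2$ is in the case of a small gap. There the leading term of $J$ is a product $ab$ of two real numbers, and its sign defines an order. In higher dimension this term is a bilinear pairing, and our argument does not decide whether locked cocycles are dense. We also rely on scalar perturbations and on perturbations depending on many coordinates. So Theorem~\ref{thm:main} makes no assertion about the subspace of cocycles with determinant one, or about the finite-dimensional space of one-step cocycles.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ba} L. Backes, \emph{From a gap in the Lyapunov spectrum to dominated splittings}, arXiv:2609.28384.

\bibitem{Bo} J. Bochi, \emph{Ergodic optimization of Birkhoff averages and Lyapunov exponents}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem{BGa} J. Bochi and E. Garibaldi, \emph{Extremal norms for fiber-bunched cocycles}, J. \'Ec. polytech. Math. 6 (2019), 947--1004.

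\bibitem{BGo} J. Bochi and N. Gourmelon, \emph{Some characterizations of domination}, Math. Z. 263 (2009), 221--231.

\bibitem{BR} J. Bochi and M. Rams, \emph{The entropy of Lyapunov-optimizing measures of some matrix cocycles}, J. Mod. Dyn. 10 (2016), 255--286.

\bibitem{BM} T. Bousch and J. Mairesse, \emph{Asymptotic height optimization for topical IFS, Tetris heaps, and the finiteness conjecture}, J. Amer. Math. Soc. 15 (2002), 77--111.

\bibitem{BQ} X. Bressaud and A. Quas, \emph{Rate of approximation of minimizing measures}, Nonlinearity 20 (2007), 845--853.

\bibitem{Co} G. Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. 205 (2016), 383--412.

\bibitem{CP} S. Crovisier and R. Potrie, \emph{Introduction to partially hyperbolic dynamics}, lecture notes, ICTP, Trieste, 2015.

\bibitem{DG} J. DeWitt and A. Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, arXiv:2309.07323.

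\bibitem{GSZ} R. Gao, W. Shen and R. Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, preprint, 2025.

\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang, \emph{Ergodic optimization theory for a class of typical maps}, preprint, 2019.

\bibitem{Ka} B. Kalinin, \emph{Liv\v sic theorem for matrix cocycles}, Ann. of Math. 173 (2011), 1025--1042.

\bibitem{KP} F. Kassel and R. Potrie, \emph{Eigenvalue gaps for hyperbolic groups and semigroups}, J. Mod. Dyn. 18 (2022), 161--208.

\bibitem{LW} J. C. Lagarias and Y. Wang, \emph{The finiteness conjecture for the generalized spectral radius of a set of matrices}, Linear Algebra Appl. 214 (1995), 17--42.

\bibitem{Mo1} I. D. Morris, \emph{Maximizing measures of generic H\"older functions have zero entropy}, Nonlinearity 21 (2008), 993--1000.

\bibitem{Mo2} I. D. Morris, \emph{A rapidly-converging lower bound for the joint spectral radius via multiplicative ergodic theory}, Adv. Math. 225 (2010), 3425--3445.

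\bibitem{Mo3} I. D. Morris, \emph{Mather sets for sequences of matrices and applications to the study of joint spectral radii}, Proc. Lond. Math. Soc. 107 (2013), 121--150.

\bibitem{Pa} K. Park, \emph{Construction and applications of proximal maps for typical cocycles}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem{Ru} D. Ruelle, \emph{Analyticity properties of the characteristic exponents of random matrix products}, Adv. Math. 32 (1979), 68--80.

\bibitem{ST} X. Su and Ph. Thieullen, \emph{Lipschitz sub-actions for locally maximal hyperbolic sets of a $C^1$ map}, Discrete Contin. Dyn. Syst. 44 (2024).

\bibitem{Ve} R. Velozo, \emph{Characterization of uniform hyperbolicity for fiber-bunched cocycles}, arXiv:1807.11335.

\bibitem{Vi} M. Viana, \emph{Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents}, Ann. of Math. 167 (2008), 643--680.

\end{thebibliography}

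\end{document}
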